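# Serre's questions on torsion in Cremona groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the field $\mathbf Q(x,y,z)$ has no automorphism of prime order $\ell\ge 11$. The same holds for the function field of every geometrically rationally connected threefold over $\mathbf Q$. It follows that $\mathbf Z/11$ and $\mathbf Z/13$ have essential dimension $4$ over $\mathbf Q$. We also show that the bound Serre proposed for torsion in Cremona groups of arbitrary rank is false.

## 1. Introduction

Let $k$ be a field, $\ell\ne\operatorname{char}k$ a prime, $\zeta$ a primitive $\ell$-th root of unity, and $t=[k(\zeta):k]$. Serre [S1, §5] proved that a reductive group of rank $n$ has no $k$-point of order $\ell$ if $\varphi(t)>n$. In [S1, §6.9] he asked two questions about the Cremona group $\mathrm{Cr}_n(k)=\operatorname{Aut}_k k(x_1,\dots,x_n)$.

1. Is it true that $\mathbf Q(x,y,z)$ has no automorphism of prime order $\ge 11$?
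2. More generally, is it true that $\mathrm{Cr}_n(k)$ has no element of order $\ell$ if $\varphi(t)>n$?

The second is repeated in [S2, 6.2].

**Previous results.** Dolgachev and Iskovskikh [DI] settled $n=2$ over perfect fields, and Serre [S2] found the sharp multiplicative bound in that case. Prokhorov and Shramov [PS], together with Birkar [Bi], showed that the finite subgroups of $\mathrm{Cr}_n(\mathbf Q)$ have bounded order. Zaitsev [Za] made this explicit for $n=3$, with a bound below $10^{17}$. Haution [Ha] showed that $\mathrm{Cr}_n(\mathbf Q)$ has no element of order $\ell^2$ if $\ell\ge n+2$.

We answer the first question positively and the second negatively.

**Theorem A.** *Let $k$ have characteristic $0$, and let $\ell\ge 11$ be a prime with $[k(\zeta):k]=\ell-1$. Then no geometrically rationally connected threefold over $k$ has a birational automorphism of order $\ell$.*

*In particular, the prime orders of automorphisms of $\mathbf Q(x,y,z)$ are exactly $2,3,5,7$.*

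These four orders already occur in $\mathrm{Cr}_2(\mathbf Q)$. The theorem applies to every number field in which $\ell$ is unramified, and it assumes no rational point.

**Corollary.** *For every prime $\ell\ge11$, the essential dimension $\operatorname{ed}_{\mathbf Q}(\mathbf Z/\ell)$ is at least $4$. Moreover,*
$$\operatorname{ed}_{\mathbf Q}(\mathbf Z/11)=\operatorname{ed}_{\mathbf Q}(\mathbf Z/13)=4.$$

*Proof.* The essential dimension is the least dimension of a faithful variety equivariantly dominated by a linear representation. Such a variety is unirational, so Theorem A gives the lower bound (multiply by a projective space if necessary). Ledet [Le] proved the upper bound $\varphi(\ell-1)$. ∎

**Theorem B.**

(i) *Let $k$ be any field with $[k(\zeta_{47}):k]=23$, for example $\mathbf Q(\sqrt{-47})$ or $\mathbf F_2$. Then $\mathrm{Cr}_{21}(k)$ has an element of order $47$, although $\varphi(23)=22$.*

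(ii) *For infinitely many $n$ there are a number field $k$ and a prime $\ell$ such that $\mathrm{Cr}_n(k)$ has an element of order $\ell$ and $\varphi(t)>n+n^{1/4}$.*

We do not settle the second question for $n=3$ over arbitrary fields, or for $k=\mathbf Q$ and $n\ge4$.

**Method.** The reduction to Fano threefolds follows Prokhorov [P1], and the treatment of anticanonical systems follows Alexeev [Al]. The arithmetic input is a trace formula modelled on Deligne–Lusztig [DL, §3], in the spirit of [S1, §6.8]. We show that a counterexample to Theorem A would give an intersection of quadrics whose fixed points are coordinate points. A localization formula then forces $1+\deg$ to be a square modulo $\ell$, which fails in every remaining case.

## 2. A trace formula

In §§2–6, $k$ and $\ell$ are as in Theorem A. Thus $t=\ell-1\ge10$ and $\varphi(t)\ge4$. We may assume that $k$ is countable, so that complex geometry applies.

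Put $G=\langle g\rangle\cong\mathbf Z/\ell$ and $\Gamma=\operatorname{Gal}(\bar k/k)$. Varieties are geometrically integral, and geometric properties refer to $\bar k$. The function field of a $k$-variety has the same $t$, so the results below also apply over it.

We use two elementary facts.

**(R)** A nontrivial representation of $G$ over a field $k'\supset k$ has dimension at least $[k'(\zeta):k']$. Over $k$ there is a single nontrivial irreducible representation $\rho$. It has dimension $t$, and over $\bar k$ it is the sum of all nontrivial characters.

**(L)** If $G$ acts nontrivially on a noetherian local $k$-algebra and trivially on its residue field, then it acts nontrivially on $\mathfrak m/\mathfrak m^2$.

**Lemma 1.** *Let $G$ act on a projective variety $Y$ of dimension at most $3$ whose tangent spaces have dimension less than $t$. Suppose that the odd $\ell$-adic cohomology of $\bar Y$ vanishes, and that each $H^{2i}(\bar Y,\mathbf Q_\ell(i))$ has a $\mathbf Q$-structure stable under $G\times\Gamma$. Then $G$ acts trivially.*

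*Proof.* Suppose not. Choose $\sigma\in\Gamma$ generating $\operatorname{Gal}(k(\zeta)/k)$. Replace $\sigma$ by its prime-to-$\ell$ component, and replace $k$ by the fixed field of $\sigma$. This does not change $t$. Now $\Gamma$ is topologically generated by $\sigma$ and has order prime to $\ell$. Hence $\sigma$ acts on $\mathbf Q_\ell(-1)$ by a primitive $t$-th root of unity $z$.

Let $U=Y\setminus Y^G$ and $O=\mathbf Z_\ell[\mu_\ell]$. Each character $\psi:G\to O^*$ gives a rank one $O$-local system $L_\psi$ on $U/G$. After inverting $\ell$, its cohomology is the $\psi$-eigenspace of $H_c^*(\bar U)$. The reduction of $L_\psi$ is the constant sheaf $\mathbf F_\ell$.

The group $\Gamma$ acts on $H^*_c(\overline{U/G},L_\psi)$ through a finite quotient of order prime to $\ell$. By the universal coefficient sequence, the alternating trace of $\sigma$ is the value of the Brauer character of $\sum(-1)^iH^i_c(\overline{U/G},\mathbf F_\ell)$. It is therefore independent of $\psi$. Since $\sum_\psi\psi(g)=0$, the alternating trace of $g\sigma$ on $H_c^*(\bar U)$ is zero.

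Stratify $Y^G$ by smooth irreducible $k$-schemes. By (L) and (R) at the generic point, no stratum is geometrically irreducible. So $\sigma$ permutes the geometric components of each stratum without fixing any. Its alternating trace on the cohomology of $Y^G$ is therefore zero.

Adding the two contributions gives
$$0=\sum_i(-1)^i\operatorname{Tr}\big(g\sigma\mid H^i(\bar Y,\mathbf Q_\ell)\big)=1+a_1z+a_2z^2+a_3z^3,\qquad a_i\in\mathbf Q.$$
This contradicts $\varphi(t)\ge4$. ∎

The lemma applies to conics and to smooth projective surfaces with $p_g=q=0$. By equivariant resolution, $G$ acts trivially on every rationally connected variety of dimension at most $2$.

**Lemma 2.** *Let $G$ act nontrivially on a rationally connected threefold $X$. Let $X\dashrightarrow Z$ be a dominant equivariant map with $\dim Z\in\{1,2\}$. Then $G$ acts trivially on $Z$, and the components of a general fibre are not uniruled.*

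*Proof.* The first assertion holds because $Z$ is rationally connected. If the fibres are uniruled, pass to the Stein factorization and then to the relative maximal rationally connected fibration. Both are canonical, so we may assume that the fibres are rationally connected. Then $G$ acts trivially on $Z$ and on the generic fibre, a contradiction. ∎

**Lemma 3.** *If $G$ acts nontrivially on a Fano threefold $X$ with Gorenstein terminal singularities, then $(-K_X)^3\le32$ or $(-K_X)^3=40$.*

*Proof.* By Namikawa [Na], $X_{\mathbf C}$ deforms to a smooth Fano threefold $X_s$ of the same degree. If that degree exceeds $32$ and is not $40$, then $b_3(X_s)=0$ by the Iskovskikh–Mori–Mukai tables [IP, Ch. 12].

The singularities of $X$ are isolated hypersurface singularities. So $H^i(X,\mathbf Q)\to H^i(X_s,\mathbf Q)$ is injective for $i\ne4$, and $X$ has no odd cohomology.

The group $H^2(X,\mathbf Q)$ is spanned by line bundles, since $H^2(\mathcal O_X)=0$. Because the singularities are isolated, $H^4(X)$ is pure and embeds in the cohomology of a resolution. Thus its dual $H_4(X,\mathbf Q)$ is spanned by divisors. These cycle classes give the required $\mathbf Q$-structures, and Lemma 1 gives a contradiction. ∎

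## 3. Fano models

A *Fano model* is a terminal Fano threefold over $k$ with a nontrivial $G$-action, on which every $G\times\Gamma$-invariant divisor class is $\mathbf Q$-Cartier and proportional to $K$.

Suppose that Theorem A fails. Regularize the action and run the equivariant minimal model program over $k$ [P2]. By Lemma 2, the result is a Fano model $X$. We will show that none exists.

Write $d=(-K_X)^3$ and $p_m=h^0(X,-mK_X)$. Reid's Riemann–Roch formula [Re, §10] and Kawamata–Viehweg vanishing give
$$c_1c_2=24-\sum\Big(r-\frac1r\Big),\tag{1}$$
$$p_m=\frac{m(m+1)(2m+1)}{12}\,d+2m+1-\sum\sum_{j=1}^m\frac{\overline{jb}\,(r-\overline{jb})}{2r}.\tag{2}$$
The outer sums run over the basket of points $\frac1r(1,-1,b)$, and bars denote residues modulo $r$.

A cyclic quotient point is its own basket. Any other point of index $r>1$ contributes at least two points of index $r$, except that a point of type $cAx/4$ contributes one of index $4$ and at least one of index $2$ [Re, §6].

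**Lemma 4.** *We have $d\le3c_1c_2$. In particular, $c_1c_2>0$.*

*Proof.* We show that $T_X$ is semistable with respect to $-K_X$. Bogomolov's inequality on a general pluri-anticanonical surface then gives the result, as in [K1].

Otherwise, let $\mathcal F$ be the maximal destabilizing subsheaf. It has positive slope, so it is closed under the Lie bracket. It is also ample on a general complete intersection curve of high degree. By the Bogomolov–McQuillan theorem [KST, Thm. 1], its general leaves are algebraic and rationally connected.

By uniqueness, $\mathcal F$ is stable under $G\times\Gamma$. Its field of first integrals defines a map contradicting Lemma 2. ∎

**Lemma 5.** *The size of the $G\times\Gamma$-orbit of a point of index $r>1$ is a multiple of $\ell$, or of $t/2$, or of $t/3$. The last alternative is needed only when $r=2$ and $3\mid t$. Consequently:*

(a) *if $X$ is not Gorenstein, then $c_1c_2\le18$;*

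(b) *every point of index $r\ge3$ is a $G$-fixed cyclic quotient point with $r=3$ or $4$, and its orbit has size divisible by $t/2$.*

*Proof.* We may assume that the geometric point is fixed by $G$. Let $Q$ be the corresponding closed point and put $s=[k(Q)(\zeta):k(Q)]$. Then $s\mid t$, and $t/s$ divides $[k(Q):k]$.

If $G$ acts nontrivially on the fibre of $\mathcal O(rK)$ at $Q$, then $s=1$. Otherwise $\mathcal O(rK)$ has an invariant local generator. The index one cover $\operatorname{Spec}\bigoplus_{i=0}^{r-1}\mathcal O(iK)$ is then defined over $k$, and $G$ acts on it preserving the $\mathbf Z/r$-grading.

By the classification of terminal singularities [Re, §6], the degrees on its cotangent space are, up to a unit,
$$(1,-1,b),\qquad (1,-1,b,0),\qquad\text{or}\qquad (1,1,3,2)\ \text{ with } r=4.$$
Each graded piece thus has dimension at most $3$, and at most $2$ if $r\ge3$. By (L) and (R), the same bounds hold for $s$. This proves the first assertion.

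Every orbit has at least four points, which gives (a). For $r\ge3$ it has at least five. Since $c_1c_2>0$, each such point contributes less than $24/5$ to the sum in (1). It is therefore a cyclic quotient point of index $3$ or $4$. Its orbit has at most $8<\ell$ points, so it is fixed by $G$. ∎

Let $n_r$ be the number of basket points of index $r$. Formulas (1) and (2) become
$$c_1c_2=24-\tfrac32n_2-\tfrac83n_3-\tfrac{15}4n_4>0,\tag{3}$$
$$d=2p_1-6+\tfrac12n_2+\tfrac23n_3+\tfrac34n_4>0,\tag{4}$$
$$p_2=5p_1-10+n_2+n_3+n_4.\tag{5}$$

**Lemma 6.** *Let $X\dashrightarrow Z$ be a dominant equivariant map to a curve, with irreducible general fibre $F\subset X$. Then $F\equiv-\alpha K_X$ with $\alpha>1$. In particular, $\dim H^0(X,-K_X)^G\le1$.*

*Proof.* Since $\bar Z\cong\mathbf P^1$ birationally, the class of $F$ is invariant. So $F\equiv-\alpha K_X$ for some $\alpha>0$. Suppose that $\alpha\le1$.

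On the minimal resolution $F'$ of the normalization of $F$, adjunction gives
$$K_{F'}+\Theta\equiv(1-\alpha)K_X|_{F'},\qquad\Theta\ge0.$$
By Lemma 2, $K_{F'}$ is pseudo-effective. Hence $\alpha=1$ and $\Theta=0$.

The surface $F$ is Cohen–Macaulay [KM, 5.25]. It is therefore normal with Du Val singularities, and $K_{F'}\equiv0$. By duality and vanishing, $H^1(\mathcal O_X)=H^2(\mathcal O_X(-F))=0$, so $H^1(\mathcal O_F)=0$. Thus $F'$ is an Enriques or K3 surface.

The group $G$ acts nontrivially on the generic fibre over $k(Z)$. Lemma 1 excludes the Enriques case. In the K3 case, $G$ fixes the regular $2$-form by (R). But a symplectic automorphism of a K3 surface cannot have prime order greater than $7$ [Ni]. So $\alpha>1$.

Two independent invariant anticanonical sections would give, after Stein factorization, a map with $\alpha\le1$. ∎

## 4. The action on anticanonical sections is nontrivial

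**Lemma 7.** *Let $m>0$ be even. Suppose that $p_m>m$ and that $G$ acts trivially on $H^0(X,-mK_X)$. Then*
$$m^3d\ge\ell\cdot\max(1,p_m-3).$$

*Proof.* Put $L=-mK_X$. Choose an equivariant resolution $\pi:\tilde X\to X$ with $\pi^*L\sim_{\mathbf Q}M+D$, where $M$ is the free moving part and $D\ge0$ is the fixed $\mathbf Q$-divisor. If the image of the map has dimension $i$, its degree is at least $p_m-i$.

If $i=1$, then $L-(p_m-1)F$ is linearly equivalent to an effective divisor, where $F$ is a fibre of the Stein factorization. This contradicts Lemma 6.

If $i=3$, the map factors through $\tilde X/G$. Hence $L^3\ge M^3\ge\ell(p_m-3)$, with $p_m\ge4$.

Suppose that $i=2$. Let $C$ be the generic fibre of the Stein factorization $\tilde X\to Z$. By Lemma 2, $G$ acts nontrivially on $C$ over $k(Z)$. We have
$$L^3\ge\pi^*L\cdot M^2\ge(p_m-2)\,L\cdot C,$$
so it suffices to show that $L\cdot C\ge\ell$.

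*Suppose that $G$ has a geometric fixed point on $C$.* By (L) and (R) it has at least $t$ of them. The Hurwitz formula gives $\deg K_C\ge t^2-2\ell>2\ell$.

Two general members $S_1,S_2\in|L|$ meet generically transversally along the image of a general fibre. Apply adjunction first to the normalization of the moving part of $S_1$, and then to the fibre. Both differents are effective, so
$$\deg K_C\le(K_X+2L)\cdot C<2L\cdot C.$$
Thus $L\cdot C>\ell$.

*Suppose that $G$ acts freely on $C$.* We have $L\cdot C=\deg D|_C>0$. Choose a component $E$ of $D$ meeting $C$. If its coefficient is at least $1$, one $G$-orbit in $D|_C$ already contributes at least $\ell$.

Otherwise $L$ is not Cartier at $\pi(E)$. Since $m$ is even, $\pi(E)$ is a point of index $3$ or $4$, and the coefficient is at least $1/4$. By Lemma 5, this point is $G$-fixed and has at least five conjugates. Each contributes at least $\ell/4$ to $\deg D|_C$. ∎

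**Proposition 8.** *The group $G$ acts nontrivially on $H^0(X,-K_X)$.*

*Proof.* Otherwise $p_1\le1$ by Lemma 6.

Suppose first that $n_3=n_4=0$. Then (3)–(5) give
$$n_2\le15,\qquad p_2=2d+2+p_1\ge3,\qquad p_2-p_1\le9<t.$$
If $p_1=1$, the square of the anticanonical section is invariant. So the nontrivial part of $H^0(-2K_X)$ has dimension less than $t$, and is zero by (R). Lemma 7 gives $8d\ge11\max(1,2d-1)$. This requires both $d\ge11/8$ and $d\le11/14$, which is impossible.

If $n_4>0$, then (3) and Lemma 5 force $n_4=t/2\in\{5,6\}$ and $n_2=n_3=0$. If $n_4=0<n_3$, they force $n_3=t/2$ and
$$(n_2,n_3)\in\{(0,5),(5,5),(0,6),(4,6),(0,8)\}.$$
Now (4) forces $p_1=1$ and leaves the four cases below, where $p_m$ is computed from (2).

| $\ell$ | $(n_2,n_3,n_4)$ | $d$ | $m$ | $p_m$ | $m^3d$ | $\ell\max(1,p_m-3)$ |
|---|---|---|---|---|---|---|
| 11 | $(5,5,0)$ | $11/6$ | 2 | 5 | $44/3$ | 22 |
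| 13 | $(4,6,0)$ | $2$ | 2 | 5 | $16$ | 26 |
| 17 | $(0,8,0)$ | $4/3$ | 2 | 3 | $32/3$ | 17 |
| 13 | $(0,0,6)$ | $1/2$ | 4 | 9 | $32$ | 78 |

In each row $m<p_m<t$, so $G$ acts trivially on $H^0(-mK_X)$. Each row contradicts Lemma 7. ∎

## 5. A Gorenstein model

Put $V=H^0(X,-K_X)$. We now know that $V\cong\rho^{\oplus j}\oplus\mathbf 1^{\oplus\varepsilon}$ with $j\ge1$ and $\varepsilon\in\{0,1\}$.

**Lemma 9.**

(a) *Let $W\subset V$ be a subrepresentation with nontrivial action, and let $E$ be an exceptional divisor over $\bar X$. For general $S\in|W|$, the multiplicity $\operatorname{ord}_E S$ is at most the discrepancy $a(E,X)$.*

(b) *The variety $X$ is equivariantly birational to a Fano threefold $Y$ with canonical Gorenstein singularities such that $H^0(Y,-K_Y)\cong V$ as representations.*

*Proof.* Resolve $|W|$ equivariantly, and let $\mathcal M$ be its moving part. Run the equivariant $(K+\mathcal M)$-minimal model program, following [Al, §1].

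The pair stays terminal. By [Al, Lemma 1.22], $\mathcal M$ therefore has only finitely many base points. At each of them, the threefold and the general member are smooth. In particular $\mathcal M$ stays nef and Cartier, so every step is a step of the ordinary $K$-program. Let $(X_1,\mathcal M_1)$ be the result.

*The result is not a Mori fibre space.* Otherwise, by Lemma 2, $X_1$ is a Fano model. Write $-K_{X_1}\equiv(1+x)H$, where $x>0$ and $H\in\mathcal M_1$ is general. Then $H$ is a smooth del Pezzo surface in the smooth locus, with $-K_H\equiv xH|_H$. Riemann–Roch on $H$ gives
$$9\le\dim W-1\le h^0(H,H|_H)=1+\tfrac12(1+x)H^3.\tag{6}$$

If $x>1$, then $H$ has no $(-1)$-curve. So $(H,H|_H)$ is $(\mathbf P^2,\mathcal O(1))$, $(\mathbf P^2,\mathcal O(2))$ or $(\mathbf P^1\times\mathbf P^1,\mathcal O(1,1))$, contrary to (6). Thus $x\le1$.

Noether's formula and $x^2H^3=K_H^2\ge1$ give
$$c_1c_2(X_1)=(1+x)\big(12+x(1-x)H^3\big)\ge12+11x+\frac1x>18.$$
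By Lemma 5(a), $X_1$ is Gorenstein, so $c_1c_2(X_1)=24$. Hence $x=1$ or $x(1+x)H^3=12$.

In the first case, (6) gives $(-K_{X_1})^3\ge64$. In the second, $(-K_{X_1})^3=12(1+x)^2/x\ge48$. Both contradict Lemma 3.

*So $K_{X_1}+\mathcal M_1$ is nef.* Take a common resolution $\pi:\hat X\to X$, $q:\hat X\to X_1$ on which $E$ appears and the moving part is free. Let $\hat S$ be the moving part of the pullback of a general $S\in|W|$. Put
$$A=K_{\hat X}+\hat S-\pi^*(K_X+S),\qquad A_1=K_{\hat X}+\hat S-q^*(K_{X_1}+q_*\hat S).$$
Then $\pi_*A\le0$. By terminality, $A_1$ is effective, and its components are exactly the $q$-exceptional divisors.

Since $K_X+S\sim0$, the divisor $A-A_1$ is nef. The negativity lemma [KM, 3.39] gives $A-A_1\le0$, and hence $A=A_1$. In particular $A\ge0$, which is (a).

Now take $W=V$. We have $K_{X_1}+\mathcal M_1\sim q_*A=0$, so $-K_{X_1}$ is nef and Cartier. It is also big: $G$ acts nontrivially on the image of the map given by $V$, so that image is a threefold by Lemma 2.

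Since $A=A_1$ is $\pi$-exceptional, every $q$-exceptional divisor is $\pi$-exceptional. So $H^0(-K_{X_1})$ embeds equivariantly in $V$. Its dimension is at least $\dim V$, so the two agree. Take $Y$ to be the anticanonical model of $X_1$. ∎

**Proposition 10.** *We have $j=1$.*

*Proof.* Suppose that $j\ge2$, so that $p_1=jt+\varepsilon\ge20$.

If $X$ is Gorenstein, then $d=2p_1-6\ge34$. By Lemma 3, $p_1=23$. Since $t$ is even, $jt=22$, which is impossible for $j\ge2$ and even $t\ge10$.

Otherwise Lemma 4, (3) and (4) give
$$5n_2+\tfrac{26}3n_3+12n_4\le78-2p_1\le38.$$
By Lemma 5, $n_3=n_4=0$ and $n_2\le7$. An orbit of non-Gorenstein points thus consists of $\nu$ points of type $\frac12(1,1,1)$, with $4\le\nu\le7$.

The fibre of $\mathcal O(-K_X)$ at such a point has dimension $3$. Let $W$ be the kernel of the evaluation of $V$ on these $\nu$ fibres. A nonzero section in $W$ has multiplicity at least $3/2$ on the exceptional plane over each point, whose discrepancy is $1/2$. By Lemma 9(a), $G$ acts trivially on $W$.

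Hence $20\le jt\le3\nu\le21$, so $t=10$ and $\nu=7$. This contradicts Lemma 5. ∎

## 6. End of the proof of Theorem A

Let $Y$ be as in Lemma 9(b), and put $N=\dim V=t+\varepsilon$. From now on $d$ denotes $(-K_Y)^3$. Riemann–Roch gives
$$d=2N-6,\qquad h^0(Y,-2K_Y)=5N-10.$$

Say that a vector has *weight* $a\in\mathbf F_\ell$ if $g$ multiplies it by $\zeta^a$. The space $V_{\bar k}$ has a basis of sections $x_a$ of weight $a$. Here $a$ runs over $\mathbf F_\ell^*$, together with $0$ if $\varepsilon=1$.

The fixed points of $G$ in $\mathbf P^{N-1}$ are the coordinate points $P_a$. The Galois group acts on the indices through multiplication by all of $\mathbf F_\ell^*$.

### Step 1. The variety $Y$ is an intersection of quadrics

By Lemma 2, the anticanonical image of $Y$ is a threefold. Therefore $|-K_Y|$ is free, since in the presence of base points its image would be a surface (see [JR]).

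The standard alternatives for canonical Gorenstein Fano threefolds [PCS, §§1–2] are then:

- $Y$ is hyperelliptic, and its image is a threefold of minimal degree;
- $Y$ is embedded and trigonal, and the quadrics containing it cut out a fourfold of minimal degree;
- $Y$ is embedded and projectively normal, and its ideal $I$ is generated by quadrics.

In the first two cases, the variety of minimal degree has degree at least $6$. It is thus a rational normal scroll, possibly a cone, with a unique ruling. By Lemma 1, $G$ acts trivially on the base of the ruling, so it preserves infinitely many linear subspaces. This is impossible, because the weights on $V$ are distinct. So the third case holds.

### Step 2. The fixed points

If $\varepsilon=1$, then $P_0\notin Y$. Otherwise $T_{P_0}Y$ would be a nonzero $k$-subrepresentation of $T_{P_0}\mathbf P^{N-1}\cong\rho$, hence the whole space. Every quadric in $I$ would be singular at $P_0$. Then $Y$ would be a cone over a surface with nontrivial $G$-action, contrary to Lemma 2.

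The holomorphic Lefschetz formula on a resolution shows that $G$ has a fixed point on $\bar Y$. By Galois symmetry,
$$\bar Y^G=\{P_a:a\ne0\}.$$

### Step 3. Four possible degrees

Write $H^0(Y,-2K_Y)\cong\rho^{\oplus r_1}\oplus\mathbf 1^{\oplus r_0}$. By projective normality, the invariants are spanned by the nonzero products $x_ax_{-a}$. So
$$r_0+r_1t=5t+5\varepsilon-10,\qquad1\le r_0\le t/2+\varepsilon.$$
These force $r_1=4$ and $r_0=t+5\varepsilon-10$.

The ideal $I$ contains a nonzero invariant quadric. For $\varepsilon=1$, this follows from $P_0\notin Y$. For $\varepsilon=0$, we would otherwise have $t-10=t/2$, that is, $\ell=21$.

Therefore $0<t+5\varepsilon-10<t/2+\varepsilon$. This leaves
$$(\ell,d)\in\{(11,16),\ (13,18),\ (17,26),\ (19,30)\}.\tag{7}$$

### Step 4. The lines through $P_1$

Let $\mathfrak m$ be the maximal ideal of $\mathcal O_{\bar Y,P_1}$, and put
$$B=\{b\ne1:\ x_b/x_1\notin\mathfrak m^2\},\qquad B^*=B\setminus\{0\}.$$
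The weights are distinct, so the functions $x_b/x_1$ with $b\in B$ give a basis of $\mathfrak m/\mathfrak m^2$.

No quadric in $I$ involves $x_a^2$ with $a\ne0$. Also, $b\in B$ if and only if no quadric in $I$ involves $x_1x_b$. For $b\ne0$, this says that the line $P_1P_b$ lies in $Y$. Its conjugates $P_aP_{ab}$ then lie in $Y$ too. We deduce three facts.

- The set $B^*$ is stable under $b\mapsto b^{-1}$.
- We have $-1\notin B^*$. Otherwise the only possible invariant quadric in $I$ would be $x_0^2$, which does not vanish on $Y$. In particular, $|B^*|$ is even.
- We have $|B^*|<t-2$. Otherwise none of the $t/2\ge5$ monomials $x_ax_{1-a}$ with $a\ne0,1$ would occur in a quadric of $I$. They would be independent on $Y$, contrary to $r_1=4$.

### Step 5. The point $P_1$ is smooth or compound Du Val

Suppose not. Then there is a crepant divisor $E$ with centre $P_1$ [KM, §5.3]. Consider the $G\times\Gamma$-invariant divisor
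$$\Delta=\frac1t\sum_{a\ne0}\{x_a=0\}\sim_{\mathbf Q}-K_Y.$$
By Step 4,
$$\operatorname{ord}_E\Delta\ge\frac{|B^*|+2(t-1-|B^*|)}t>1.$$
So the log canonical threshold $c$ of $\Delta$ is less than $1$, and $-(K_Y+c\Delta)$ is ample.

Distinct minimal log canonical centres of $(Y,c\Delta)$ are disjoint. Every union of centres is connected, by Ambro–Fujino vanishing [Fu, §§9, 11]. So there is a unique minimal centre $Z$. It is defined over $k$ and stable under $G$.

By subadjunction [K2], $Z$ carries a klt log Fano structure. It is therefore rationally connected of dimension at most $2$, and $G$ fixes it pointwise by Lemma 1. So $Z$ is one of the points $P_a$ with $a\ne0$. None of these is defined over $k$, a contradiction.

### Step 6. The local weights

The section $x_1$ generates $\mathcal O(-K_Y)$ at $P_1$. So the fibre of $\mathcal O(K_Y)$ there has weight $-1$.

If $P_1$ is smooth, parity gives $B=\{0,b,b^{-1}\}$. Summing the cotangent weights gives
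$$-1+(b-1)+(b^{-1}-1)=-1.$$
This forces $b=1$, which is excluded.

So $P_1$ is a hypersurface double point, and $B=B^*=\{b_1,b_2,b_3,b_4\}$. The local coordinates $y_i=x_{b_i}/x_1$ have weights $w_i=b_i-1$. Let $f(y)$ be a semi-invariant local equation, of weight $e$.

By Step 4, $f$ vanishes on the four coordinate axes. After renumbering, its quadratic part therefore involves $y_1y_2$, so $e=w_1+w_2$. The residue of $dy_1\cdots dy_4/f$ generates $\mathcal O(K_Y)$ and has weight $w_3+w_4$. Hence
$$b_3+b_4=1.\tag{8}$$

### Step 7. Localization

The $G$-equivariant Chow ring of $\mathbf P^{N-1}_{\bar k}$ modulo $\ell$ is
$$\mathbf F_\ell[h,u]\Big/\prod_a(h-au).$$
The hyperplane $\{x_b=0\}$ has class $h-bu$, and restriction to $P_a$ sends $h$ to $au$.

The class of $Y$ is a form $\Phi(h,u)$ of degree $N-4$, in which $h^{N-4}$ has coefficient $d$. Lagrange interpolation for $h^3\Phi(h,1)$ gives
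$$d=\sum_{a\ne0}\frac{a^3\,\Phi(a,1)}{\prod_{b\ne a}(a-b)}\qquad\text{in }\mathbf F_\ell.$$

Near $P_1$, the variety $Y$ is a complete intersection. Its equations have weights $e$ and $b-1$ for $b\notin B\cup\{1\}$. The self-intersection formula gives
$$\Phi(1,1)=-e\prod_{b\notin B\cup\{1\}}(1-b).$$
So the term $a=1$ equals $-e/(w_1w_2w_3w_4)$.

At $P_a$ all local weights are multiplied by $a$, so all $t$ terms are equal. Since $t=-1$ in $\mathbf F_\ell$,
$$d=\frac{w_1+w_2}{w_1w_2w_3w_4}.\tag{9}$$

The set $B$ consists of two pairs of inverses, which leaves two cases.

- If $b_3b_4=1=b_1b_2$, then $w_1w_2=-(w_1+w_2)$, and $w_3w_4=1$ by (8). So (9) gives $d+1=0$.
- Otherwise we may take $b_1=b_3^{-1}$ and $b_2=b_4^{-1}$. Put $\beta=b_3b_4$. By (8),
$$(w_1,w_2,w_3,w_4)=(b_4/b_3,\ b_3/b_4,\ -b_4,\ -b_3).$$
So (9) gives $d=(1-2\beta)/\beta^2$, and $d+1=\big((1-\beta)/\beta\big)^2$.

In both cases $d+1$ is a square modulo $\ell$. But in the four cases of (7), $d+1$ is
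$$6\bmod11,\qquad6\bmod13,\qquad10\bmod17,\qquad12\bmod19.$$
All four are quadratic nonresidues. This contradiction proves Theorem A. ∎

## 7. Counterexamples in higher rank

We return to a general field $k$, with $t=[k(\zeta):k]$. Let $G$ act on the $t$-dimensional $k$-space $V=k(\zeta)$ by multiplication by $\zeta$. This representation is irreducible. Its weights are distinct and form a coset of the subgroup of order $t$ in $\mathbf F_\ell^*$. After choosing the generator $g$ suitably, the weights on $V^*$ are that subgroup itself.

When $t$ is large relative to $\ell$, there are enough invariant forms to impose singularities that force rationality.

### Proof of Theorem B(i)

The weights are the $23$ nonzero squares modulo $47$. The triples
$$\{1,4,42\},\ \{1,9,37\},\ \{1,12,34\},\ \{1,14,32\},\ \{1,18,28\},\ \{1,21,25\}$$
consist of squares and have sum zero. By scaling, every square lies in at least six such triples. So the space of invariant cubic forms on $V$ has dimension at least $6\cdot23/3=46$.

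Choose $k$-coordinates $x,y_1,\dots,y_{22}$. The vanishing of the coefficients of $x^3$ and of the $x^2y_i$ imposes $23$ linear conditions. There is therefore a nonzero invariant cubic
$$f=xQ(y)+C(y).$$

Suppose that $f$ has an irreducible factor $h$ independent of $x$. Since $f$ has at most three factors, $G$ preserves $h$ up to a scalar. The polynomial $h$ is invariant under translations along the $x$-axis, hence along all $G$-translates of that axis. These span $V$, so $h$ is constant, a contradiction.

Thus $Q\ne0$, and $Q$ and $C$ are coprime. The cubic $\{f=0\}\subset\mathbf P^{22}$ is geometrically integral. Projection to the $y$-coordinates is a birational map to $\mathbf P^{21}$ over $k$. The action of $G$ on the cubic is nontrivial, since $G$ has only finitely many fixed points in $\mathbf P^{22}$. ∎

### Proof of Theorem B(ii)

**Proposition 11.** *Let $\delta>0$, and let $\ell$ be sufficiently large in terms of $\delta$. If $\operatorname{char}k=0$ and $t\ge\ell^{1/2+\delta}$, then $\mathrm{Cr}_n(k)$ has an element of order $\ell$ for some*
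$$n\le t-t\,\ell^{-1/2-\delta}.$$

*Proof.* Fix an integer $e\ge3$ with $e\delta>1$. Implied constants depend only on $e$.

*Counting invariants.* Put $\eta(u)=\sum_a\exp(2\pi iau/\ell)$, summed over the weights. Parseval's identity gives $\sum_u|\eta(u)|^2=t\ell$. Since $\eta$ is constant on multiplicative cosets of size $t$, we have $|\eta(u)|\le\sqrt\ell$ for $u\ne0$. The number of $e$-tuples of weights with sum zero is therefore
$$\frac1\ell\sum_u\eta(u)^e\ge\frac{t^e}\ell-t\,\ell^{(e-2)/2}\ge\frac{t^e}{2\ell}.$$
So the invariant forms of degree $e$ span a space of dimension at least $t^e/(2\,e!\,\ell)$.

*Imposing linearity.* Put $c=\lfloor t/\sqrt{4\,e!\,\ell}\rfloor$, and let $\Lambda\subset V$ be the span of $1,\zeta,\dots,\zeta^{c-1}$. Choose coordinates $(x_1,\dots,x_c,y)$ with $\Lambda=\{y=0\}$.

At most $c^2t^{e-2}$ monomials of degree $e$ have degree at least $2$ in $x$. So the space $W$ of invariant forms of degree $e$ that have degree at most $1$ in $x$ satisfies
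$$\dim W\ge t^e/(4\,e!\,\ell).$$

*Estimating ranks.* Let $\Psi:V\to W^*$ be the evaluation map, and let $\tau$ be the dimension of its image. A general affine subspace of dimension $\tau$ dominates this image, so restriction to it is injective on $W$. Hence $\dim W\le(\tau+1)^e$, and $\tau\gg t\,\ell^{-1/e}$.

Let $s\le c$ be the generic rank of $d\Psi$ on $\Lambda$. Since $\Psi$ is $G$-invariant, its generic rank on every translate $g^i\Lambda$ is also $s$. The space $V$ is the sum of $\lceil t/c\rceil$ such translates. So $\tau\le s\lceil t/c\rceil$, and
$$s\gg t\,\ell^{-1/2-1/e}.$$
Also $s\le c<\tau$ for large $\ell$.

*The rational variety.* Choose general $f_1,\dots,f_{s-1}\in W$. Let $Z\subset V$ be their common zero locus outside the base locus of $W$. The image in $\mathbf P(W^*)$ has dimension $\tau-1>s-1$. So $Z$ is geometrically integral by Bertini's theorem. It is stable under $G$, which acts freely on it.

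Over $k(y)$, the equations $f_i=0$ are affine linear in $x$, with independent linear parts. They define an affine space of dimension $c-s+1$. The base locus has dimension at most $c-s$ there. Hence $Z$ is $k$-rational of dimension $t-s+1$. Since $1/e<\delta$, this gives the required bound for large $\ell$. ∎

By Baker and Harman [BH], there are infinitely many primes $\ell$ such that $\ell-1$ has a prime factor $t>\ell^{0.67}$. Let $k\subset\mathbf Q(\zeta)$ be the subfield with $[\mathbf Q(\zeta):k]=t$. Apply Proposition 11 with $\delta=0.001$.

Since $\mathrm{Cr}_n\subset\mathrm{Cr}_{n+1}$, we may take $n=\lfloor t-t\ell^{-0.501}\rfloor$, which tends to infinity. We have $t\ell^{-0.501}>t^{0.252}$. So $\varphi(t)=t-1>n+n^{1/4}$ for large $\ell$. This proves Theorem B(ii). ∎
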